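# Extinction of a Critical Epidemic over a Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that the susceptible-infected-removed (SIR) epidemic on $\mathbb Z^d$ dies out at its critical infection rate, for every $d\ge2$ and every distribution of the infectious period. With a random infectious period, the outbreak is a cluster of a dependent, directed percolation model. The main step is a gluing inequality for arbitrary finite directed networks with independent edges. If each member of a set of relays reaches a target with probability close to one, then the root is unlikely to reach a relay and yet miss the target, however many relays there are. This extends a conjecture of Kozma and Nitzan to directed networks, where its sharp form is false. The proof measures dependence by diffusion at the margin, and uses the fact that missing edges move this measure in a known direction.

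## 1. Introduction

Whether a diffusion that passes between neighbors can spread without bound is a basic question in epidemiology, physics and the study of social networks. Its classical spatial model is the SIR epidemic on $\mathbb Z^d$. Each infected person transmits to her neighbors at rate $\lambda$ for a random length of time and is then removed (Mollison, 1977; Kuulasmaa, 1982). Below a critical rate $\lambda_c$ every outbreak is finite, and above it an infinite outbreak is possible. The transition has long been expected to be continuous (Grassberger, 1983), which requires the epidemic to die out at $\lambda_c$ itself. To our knowledge this has remained unproved for $d\ge3$, even for an exponential infectious period. This paper proves it for every $d\ge2$ and every distribution of that period.

Three features make the problem difficult. First, a long infectious period helps all of a person's outgoing transmissions at once, so the outbreak is not a cluster of an undirected graph. Second, a chain of infections can return to a region that has already been examined, where failed transmissions now block it. Third, the usual remedy for this blocking is to raise the infection rate slightly, which is not allowed at the critical point.

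We overcome these difficulties with a measure of diffusion at the margin, a term from He and Song (2018). They express the marginal effect of one person's switch as a covariance. They then observe that, with nonnegative spillovers, edges missing from the researcher's graph bias this measure in a known direction, so that a one-sided conclusion survives. Both steps have loose analogues here, with edges in the place of people. Our argument has three parts.

First, we write the covariance between reaching a node and reaching a target as a sum of marginal effects along the edges that every path to the node must use. We control this sum for all nodes at once, with a constant that does not depend on the network.

Second, we show that deleting edges can only raise these marginal effects. One bound therefore covers every pattern of failed transmissions. This yields the gluing inequality.

Third, we use the gluing inequality to carry an outbreak from box to box without changing the infection rate. The construction needs only an estimate in a finite box, so survival at one rate implies survival at all nearby rates.

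**Related Literature**

For undirected bond percolation, the absence of an infinite critical cluster is classical when $d=2$ (Harris, 1960; Kesten, 1980) and follows from the lace expansion when $d\ge11$ (Fitzner and van der Hofstad, 2017). Barsky, Grimmett and Newman (1991) treat half-spaces, and Bezuidenhout and Grimmett (1990) treat the contact process. For the SIR epidemic, Cox and Durrett (1988) and Andjel, Chabot and Saada (2015) prove shape theorems above the critical rate.

The closest work is Kozma and Nitzan (2024). They conjecture a gluing inequality for undirected graphs and show that it rules out critical bond percolation in all dimensions. Our renormalization adapts theirs, which builds on Grimmett and Marstrand (1990). According to our recollection, a machine-generated and formally verified proof of the undirected conjecture was announced by Anthropic in 2026. We have not consulted that proof, and we claim no priority for bond or site percolation, although both are special cases of our theorem. Our contributions are the directed inequality and its consequence for epidemics.

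Several tools are borrowed. Decomposing a cluster along its pivotal edges goes back to Aizenman and Newman (1984) and Menshikov (1986). Our bound on marginal effects is a relative of Lyons's (1992) bound for percolation on trees. The sign properties come from the submodularity of cascades (Kempe, Kleinberg and Tardos, 2003) and from an inequality of van den Berg and Kahn (2001), extended by van den Berg, Häggström and Kahn (2006).

Section 2 introduces the model and the measure of diffusion. Section 3 presents the gluing inequality, and Section 4 applies it to the epidemic. Section 5 concludes. All proofs are in the Supplemental Note.

## 2. Measuring Diffusion over a Directed Network

### 2.1 An Epidemic Model

The sites $x\in\mathbb Z^d$ have i.i.d. infectious periods $D_x\in[0,\infty)$. While infectious, $x$ contacts each of its $2d$ nearest neighbors at rate $\lambda$. Given $D_x$, it therefore contacts each neighbor independently with probability $\tau_x=1-e^{-\lambda D_x}$.

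More generally, we let the $\tau_x$ be i.i.d. with any law $\nu$ on $[0,1]$. Let $\mathcal N_x$ be the set of neighbors that $x$ would contact, and draw an arrow from $x$ to each of them. The sites eventually infected from $x$ are those reachable along arrows. We write $\theta(\nu)$ for the probability that infinitely many sites are reachable from the origin.

The arrows leaving a site are dependent, but the dependence can be removed by adding nodes.

**Lemma 2.1.** *For every $\nu$, the set $\mathcal N_x$ has the law of the set of neighbors reached from $x$ through a finite collection of auxiliary nodes joined by independent directed edges.*

### 2.2 Tracing an Outbreak

A ***network*** consists of a finite directed multigraph, a probability $p_e$ for each edge, a root $o$, a target set $T$ of nodes, and a fixed ordering of the edges. An edge $e=(b,c)$ has tail $b$ and head $c$. It is open ($\omega_e=1$) with probability $p_e$ and closed otherwise, independently of the other edges. We write $X\to Y$ if an open path, possibly of length zero, leads from a node of $X$ to a node of $Y$. Let $F=1\{o\to T\}$.

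A ***record*** $\xi$ specifies the states of some edges, and $\xi[e=i]$ is the record obtained by adding $\omega_e=i$. Under $P_\xi$, the recorded edges are fixed and the others keep their original law. Define
$$V(\xi)=\mathbf E_\xi F,\qquad W(\xi)=1-V(\xi),\qquad V_0=P\{o\to T\}.$$

An edge is ***available*** at $\xi$ if it is not recorded and its tail is reached from $o$ by recorded open edges. The ***tracing*** starts from the empty record and queries the first available edge until none is left. Let $\xi_e$ be the record just before $e$ is queried, and $\xi_\infty$ the final record. Under $P$, the values of $V$ along the tracing form a martingale from $V_0$ to $F$.

For a set $Z$ of edges, $P^Z$ is the law under which the edges of $Z$ are closed and the others are unchanged. We think of $Z$ as a set of missing edges. The functions $V$ and $W$ always refer to the original probabilities.

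### 2.3 Diffusion at the Margin

For an unrecorded edge $e$, define its absolute and relative marginal effects by
$$\Delta_e(\xi)=V(\xi[e=1])-V(\xi[e=0]),\qquad r_e(\xi)=\frac{\Delta_e(\xi)}{W(\xi[e=0])}.$$
For a node or set of nodes $Y$ with $o\to Y$, let $\mathsf{Br}(Y)$ be the set of edges that lie on every open path from $o$ to $Y$. Let $\mathsf{Br}(Y)$ be empty if $o\not\to Y$.

**Lemma 2.2.** *(i) Let $e\notin Z$, and let $h$ be a function of $\xi_e$, set to zero when $e$ is not queried. For every node $v$,*
$$\mathbf E^Z\big[(\omega_e-p_e)\,h\,1\{o\to v\}\big]=(1-p_e)\,\mathbf E^Z\big[h\,1\{e\in\mathsf{Br}(v)\}\big].$$

*(ii) Let $e\ne f$ be available at $\xi$. Then*
$$\Delta_e(\xi[f=1])\le\Delta_e(\xi)\le\Delta_e(\xi[f=0]).$$
*If $W(\xi)>0$, then also $r_e(\xi)\le r_e(\xi[f=0])$.*

Part (i) turns a covariance into a marginal effect. Part (ii) gives the direction in which a missing edge acts. We define the ***diffusion at the margin*** along the route to $v$ as
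$$L(v)=\sum_{e\in\mathsf{Br}(v)}m_e,\qquad m_e=(1-p_e)\Delta_e(\xi_e).$$
Since $F-V_0$ is the sum of $(\omega_e-p_e)\Delta_e(\xi_e)$ over the queried edges, part (i) gives $\mathrm{Cov}(F,1\{o\to v\})=\mathbf E L(v)$.

We will need to bound this measure when both $v$ and $Z$ are random. The next result provides one bound for all choices.

**Proposition 2.1.** *In every network there are random variables $K(v)\ge0$, determined by $\xi_\infty$ and equal to zero unless $o\to v$, with the following properties.*

*(i) $\mathbf E^ZL(v)\le\mathbf E^ZK(v)$ for every node $v$ and every set $Z$ of edges.*

*(ii) With $K^*=\max_vK(v)$, for every $s>0$,*
$$\mathbf E\,(V_0+K^*-s)_+\le 441\,V_0/s.$$
*In particular, taking $s=21$ gives $\mathbf EK^*\le42$.*

To construct $K$, we add up marginal effects along the route until they pass a threshold, and then restart in the part of the network that lies beyond. Restarting can only raise the expected sum. Each restart also loses a fixed fraction of the probability of reaching the target, so the contributions of successive restarts are summable.

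## 3. A Gluing Inequality

**Theorem 3.1.** *In any network, let $A$ be a set of nodes such that $P\{a\to T\}\ge1-\delta$ for all $a\in A$, where $0<\delta<1/2$. Then*
$$P\{o\to A,\ o\not\to T\}\le 6\left(\log\frac1{2\delta}\right)^{-1/3}.$$

We call the members of $A$ ***relays***. A union bound would give $|A|\delta$. The point of the theorem is that its bound depends neither on $|A|$ nor on the network.

For undirected graphs, Kozma and Nitzan (2024) conjectured the sharp inequality
$$P\{o\to T\}\ge P\{o\to A\}\min_{a\in A}P\{a\to T\},$$
which would give the bound $\delta$. Both statements fail for directed networks. Take three relays and one target node $t$. Let the edges $(o,a_i)$ and $(a_i,t)$ have probability $1/2$, and let the edges $(a_i,o)$ have probability one. Then
$$P\{o\to A\}=\tfrac{56}{64},\qquad P\{a_i\to t\}=\tfrac{46}{64},\qquad P\{o\to t\}=\tfrac{37}{64}.$$
The probability in Theorem 3.1 is $19/64$, whereas $\delta=18/64$.

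The intuition behind the theorem is as follows. Suppose that the root reaches a relay but misses the target, and let $a$ be the first relay reached in a fixed list. The outbreak then lives in a network with missing edges, namely those entering the nodes that reach $T$ or an earlier relay. If we restore these edges and sample them afresh, the probability of missing the target falls to at most $\delta$ on average, because $a$ has been reached. The logarithm of this probability must therefore have dropped a long way during the tracing. That drop consists of a fluctuation term and the diffusion at the margin along the route to $a$. Both are bounded by their counterparts in the network with missing edges, and Proposition 2.1 keeps the second of these of constant size.

## 4. Extinction at the Critical Point

We give the laws on $[0,1]$ the topology of weak convergence.

**Theorem 4.1.** *Let $d\ge2$. Suppose that $\nu$ is not the point mass at $1$ and that $\theta(\nu)>0$. Then $\theta(\nu')>0$ for every $\nu'$ in some neighborhood of $\nu$.*

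For a given distribution of the infectious period, let $\nu_\lambda$ be the law of $1-e^{-\lambda D_x}$, and let $\lambda_c=\inf\{\lambda:\theta(\nu_\lambda)>0\}$.

**Corollary 4.1.** *For every $d\ge2$ and every distribution of the infectious period with $\lambda_c<\infty$, we have $\theta(\nu_{\lambda_c})=0$. Moreover, $\theta(\nu_\lambda)\to0$ as $\lambda\downarrow\lambda_c$.*

No moment or regularity condition on the infectious period is needed. A constant $\tau_x$ gives bond percolation, and $\tau_x\in\{0,1\}$ gives site percolation. The proof also shows that an epidemic that can survive in $\mathbb Z^d$ can survive, with the same $\nu$, in a two-dimensional slab of finite thickness.

## 5. Conclusion

This paper established a gluing inequality for directed networks and used it to show that a critical SIR epidemic on $\mathbb Z^d$ dies out. The argument represents dependence as diffusion at the margin and signs the effect of missing edges.

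Two questions remain. First, we do not know the best rate in Theorem 3.1, and we have not tried to optimize the logarithmic one. Second, the gluing inequality needs no symmetry, but our renormalization uses the symmetries of the lattice. It would be interesting to treat epidemics whose transmission rates differ across directions.

---

# Supplemental Note

Part A collects preliminary results. Parts B and C prove Proposition 2.1 and Theorem 3.1. Part D proves the results of Section 4.

We use two standard correlation inequalities. *Harris's inequality* says that, under a product measure, increasing events are positively correlated. The *four functions theorem* (Ahlswede and Daykin, 1978) concerns nonnegative functions on the subsets of a finite set. If $f_1(S)f_2(S')\le f_3(S\cup S')f_4(S\cap S')$ for all $S,S'$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

For a function $g$ of $\omega$, let $\nabla_eg$ be its value with $e$ open minus its value with $e$ closed. Thus $\Delta_e(\xi)=\mathbf E_\xi\nabla_eF$. Also, $e\in\mathsf{Br}(Y)$ if and only if $\omega_e=1$ and $\nabla_e1\{o\to Y\}=1$.

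## A. Preliminary Results

**Proof of Lemma 2.1:** The law of $\mathcal N_x$ depends only on the first $2d$ moments of $\nu$. By Carathéodory's theorem we may assume that $\nu$ consists of finitely many atoms $t_1<\dots<t_n$. Put $t_0=0$.

Attach a directed chain $x,x_1,\dots,x_n$ to $x$. The edge into $x_1$ has probability one. For $i\ge2$, the edge into $x_i$ has probability $\nu([t_i,1])/\nu([t_{i-1},1])$. Join $x_i$ to each neighbor of $x$ by an edge of probability $(t_i-t_{i-1})/(1-t_{i-1})$. With probability $\nu(\{t_i\})$ the chain is open exactly up to $x_i$. Given this, each neighbor is reached independently with probability $t_i$. ∎

It follows that Harris's inequality holds for the arrows of the epidemic.

The next lemma is the inequality of van den Berg and Kahn. We include their argument in the directed setting.

**Lemma A.1.** *Let $q(X)=P\{X\not\to T\}$. Then $q(X)q(Y)\le q(X\cup Y)q(X\cap Y)$.*

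**Proof:** We use induction on the number of nodes. Let $I=X\cap Y$. If $I$ is empty, the claim is Harris's inequality. If $I$ meets $T$, the left side is zero.

Otherwise, let $\mu$ be the law of the set of nodes outside $I$ that receive an open edge from $I$. It is a product measure. Let $q'$ be the analogue of $q$ after $I$ is deleted. For every $X'\supset I$,
$$q(X')=\sum_S\mu(S)\,q'\big((X'\setminus I)\cup S\big).$$
By the induction hypothesis and the monotonicity of $q'$,
$$q'\big((X\setminus I)\cup S\big)\,q'\big((Y\setminus I)\cup S'\big)\le q'\big(((X\cup Y)\setminus I)\cup S\cup S'\big)\,q'(S\cap S').$$
Since $\mu(S)\mu(S')=\mu(S\cup S')\mu(S\cap S')$, the four functions theorem gives the result. ∎

**Proof of Lemma 2.2:** (i) Given $\xi_e$, the state $\omega_e$ is independent of the other unrecorded edges. Both sides therefore have conditional expectation
$$p_e(1-p_e)\,h\,\mathbf E^Z[\nabla_e1\{o\to v\}\mid\xi_e].$$

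(ii) Let $c$ and $c'$ be the heads of $e$ and $f$. Their tails are reached from $o$ by recorded open edges. On configurations extending $\xi$, opening $e$ or $f$ is thus equivalent to deleting that edge and adding its head to the source $\{o\}$. Hence, for every $Y$,
$$\nabla_e1\{o\to Y\}\ \text{ is nonincreasing in }\omega_f\text{ on configurations extending }\xi.\tag{A.1}$$
Taking $Y=T$ proves the claim about $\Delta_e$.

Next, let $W_{ij}=W(\xi[e=i][f=j])$. Apply Lemma A.1 to $\{o,c\}$ and $\{o,c'\}$, with the recorded edges fixed and with $e,f$ deleted. This gives $W_{10}W_{01}\le W_{11}W_{00}$. Therefore
$$1-r_e(\xi)=\frac{p_fW_{11}+(1-p_f)W_{10}}{p_fW_{01}+(1-p_f)W_{00}}\ge\frac{W_{10}}{W_{00}}=1-r_e(\xi[f=0]).\qquad∎$$

The following lemma says that postponing a query raises its weighted marginal effect. We write $\mathbf E^Z_\xi$ for expectation under $P^Z$ with the edges of $\xi$ fixed.

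**Lemma A.2.** *Let $f$ be available at $\xi$. Starting from $\xi$, query available edges other than $f$ by any rule based on the answers so far, and let $\hat\xi$ be the record at which the rule stops. Let $g=g_0\nabla_f1\{o\to v\}$, where $g_0\ge0$ is nonincreasing in every edge not recorded in $\xi$. Then*
$$\mathbf E^Z_\xi\big[g\,\Delta_f(\hat\xi)\big]\ge\Delta_f(\xi)\,\mathbf E^Z_\xi g.$$

**Proof:** At the current record $\xi'$, put $X=\Delta_f(\xi')$ and $Y=\mathbf E^Z_{\xi'}g$. Suppose that $e$ is queried next.

If $e\notin Z$, both $X$ and $Y$ take a martingale step. By (A.1), both new values are nonincreasing in $\omega_e$, so their conditional covariance is nonnegative. If $e\in Z$, it is found closed. Then $Y$ is unchanged, and $X$ does not decrease by Lemma 2.2(ii). Thus $XY$ is a submartingale, and the result follows. ∎

## B. Proof of Proposition 2.1

### B.1 Bridges

For an edge $e=(b,c)$, let $O_e$ be the set of nodes reached from $o$ without using $e$. Call $e$ a ***bridge*** if it is open, $b\in O_e$ and $c\notin O_e$. Every edge of any set $\mathsf{Br}(Y)$ is a bridge.

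For a bridge $e$, let $G^e$ be the network induced on the nodes outside $O_e$, with root $c$ and the inherited ordering of edges. Its target $T^e$ is $T$ if $T\cap O_e=\varnothing$, and is empty otherwise. A superscript $e$ marks objects computed in $G^e$. For example, $V_0^e$ is the probability that $c\to T^e$ in $G^e$. Let $\zeta_e$ be the record of all edges with tail in $O_e$.

**Lemma B.1.** *Let $e=(b,c)$ be a bridge.*

*(i) $e\in\mathsf{Br}(v)$ if and only if $c\to v$ in $G^e$. In that case $\mathsf{Br}(v)$ is the disjoint union of $\mathsf{Br}(b)$, $\{e\}$ and $\mathsf{Br}^e(v)$. The same holds for $T$, with $T^e$ as the destination in $G^e$.*

*(ii) The record $\zeta_e$ determines that $e$ is a bridge, the set $\mathsf{Br}(b)$, and the tracing up to the query of $e$. Given $\zeta_e$, the edges of $G^e$ retain their product law, under both $P$ and $P^Z$.*

*(iii) The queries that fall in $G^e$ form the tracing of $G^e$. For each such edge $f$,*
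$$\Delta_f(\xi_f\cup\zeta_e)=\Delta_f^e(\xi_f^e).$$
*Moreover, $\Delta_e$ evaluated at $\zeta_e$ with $e$ erased equals $V_0^e$.*

**Proof:** The only open edge leaving $O_e$ is $e$. Hence the simple open paths from $o$ to a node outside $O_e$ are exactly those that consist of a simple open path to $b$ in $O_e$, then $e$, then a simple open path from $c$ in $G^e$. This proves (i).

For a fixed set $O$, the event $O_e=O$ depends only on edges with tail in $O$. Until $e$ is queried, the tracing queries only edges with tail in $O_e$. This proves (ii).

No edge of $G^e$ is available before $e$ is queried. Afterwards, an edge of $G^e$ is available exactly when it is available in $G^e$ at the restricted record. The first available edge overall, when it lies in $G^e$, is also the first available edge of $G^e$. So the two tracings agree on $G^e$.

Finally, given $\zeta_e$, we have $F=1$ if $T$ meets $O_e$, and $F=1\{c\to T\text{ in }G^e\}$ otherwise. With $e$ closed instead, $F=1\{T\cap O_e\ne\varnothing\}$. The two formulas in (iii) follow. ∎

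### B.2 Construction of $K$

For a queried edge $e$, define
$$V_e^+=V(\xi_e[e=1]),\qquad u_e=\frac{m_e}{\sqrt{V_e^+}},\qquad Q(Y)=\sum_{e\in\mathsf{Br}(Y)}u_e,$$
with $0/0=0$. Call a bridge $e=(b,c)$ a ***checkpoint*** if
$$Q(b)\le6<Q(b)+u_e.$$
Whether $e$ is a checkpoint is determined by $\zeta_e$. By Lemma B.1(i), the set $\mathsf{Br}(v)$ contains exactly one checkpoint when $Q(v)>6$, and none otherwise. The same is true of $\mathsf{Br}(T)$.

Since $G^e$ has fewer nodes than the original network, we can define $K$ recursively:
$$K(v)=\begin{cases}L(v),&\text{if }Q(v)\le6,\\ L(b)+V_0^e+K^e(v),&\text{if }e=(b,c)\text{ is the checkpoint in }\mathsf{Br}(v).\end{cases}$$
By induction, $K(v)$ is determined by the edges whose tails are reached from $o$, that is, by $\xi_\infty$. It is zero unless $o\to v$.

### B.3 Proof of Part (i)

We use induction on the number of nodes. Fix $Z$ and $v$. For an edge $f=(b',c')$, let $\mathcal E_f$ be the event that $f\in\mathsf{Br}(v)$ and $Q(c')>6$. On this event, let $e$ be the checkpoint in $\mathsf{Br}(v)$. Put $\hat m_f=V_0^e$ if $f=e$, and $\hat m_f=m_f^e$ otherwise. We claim that
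$$\mathbf E^Z[m_f1_{\mathcal E_f}]\le\mathbf E^Z[\hat m_f1_{\mathcal E_f}].\tag{B.1}$$

Both sides vanish if $f\in Z$. Otherwise, condition on $\xi_f=\xi$. Choose a simple path $f_1,\dots,f_{n-1}$ of recorded open edges from $o$ to $b'$, and put $f_n=f$. The numbers $u_{f_1},\dots,u_{f_n}$ are fixed by $\xi$, and
$$Q(b')=\sum_{j<n}u_{f_j}1\{o\not\to b'\text{ without }f_j\}.$$
This is nonincreasing in all unrecorded edges and does not depend on $\omega_f$. Hence $1_{\mathcal E_f}=\omega_fg$, where
$$g=1\{Q(b')+u_f>6\}\,\nabla_f1\{o\to v\}$$
has the form required in Lemma A.2 and does not depend on $\omega_f$.

We now continue from $\xi$ in stages $j=1,\dots,n$. Let $O^j$ be the set of nodes reached from $o$ without using any of $f_j,\dots,f_n$. These sets increase with $j$, and $O^n=O_f$. At stage $j$, query every unrecorded edge other than $f$ with tail in $O^j$. This can be done by querying available edges one at a time.

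For $j<n$, stage $j$ reveals whether $f_j\in\mathsf{Br}(b')$:

- If $O^j$ contains the head of one of $f_j,\dots,f_{n-1}$, then $b'$ is reached without $f_j$.
- If not, the tails of $f_{j+1},\dots,f_n$ lie outside $O^j$. Then $O^j=O_{f_j}$ and $f_j\in\mathsf{Br}(b')$.

Stop after the first stage $j<n$ at which $\sum_{i\le j}u_{f_i}1\{f_i\in\mathsf{Br}(b')\}>6$. If there is no such stage, stop after stage $n$.

The resulting record $\hat\xi$ does not depend on $\omega_f$. On $\mathcal E_f$, it equals $\xi\cup\zeta_e$ with $f$ left unrecorded. Lemma B.1(iii) then gives $(1-p_f)\Delta_f(\hat\xi)\le\hat m_f$ on $\mathcal E_f$. By Lemma A.2,
$$\begin{aligned}\mathbf E^Z_\xi[m_f1_{\mathcal E_f}]&=p_f(1-p_f)\,\Delta_f(\xi)\,\mathbf E^Z_\xi g\\&\le p_f(1-p_f)\,\mathbf E^Z_\xi\big[g\,\Delta_f(\hat\xi)\big]\le\mathbf E^Z_\xi[\hat m_f1_{\mathcal E_f}].\end{aligned}$$
This proves (B.1).

Summing (B.1) over $f$ and using Lemma B.1(i), we obtain
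$$\mathbf E^ZL(v)\le\mathbf E^Z\big[L(v)1\{Q(v)\le6\}\big]+\sum_{e=(b,c)}\mathbf E^Z\big[(L(b)+V_0^e+L^e(v))\,1\{e\text{ is a checkpoint in }\mathsf{Br}(v)\}\big].$$
In the term for $e$, condition on $\zeta_e$. Both $L^e(v)$ and $K^e(v)$ vanish unless $c\to v$ in $G^e$. The induction hypothesis therefore lets us replace $L^e(v)$ by $K^e(v)$. The right side then becomes $\mathbf E^ZK(v)$. ∎

### B.4 Proof of Part (ii)

We first show that
$$\mathbf E\sum_{e\text{ checkpoint}}V_0^e\le\frac49V_0.\tag{B.2}$$
By Lemma B.1(i) and (ii), the left side equals $P\{Q(T)>6\}$. Since $P\{e\in\mathsf{Br}(T)\mid\xi_e\}=p_e\Delta_e(\xi_e)$,
$$\mathbf EQ(T)=\mathbf E\sum_{e\text{ queried}}\frac{p_e(1-p_e)\Delta_e(\xi_e)^2}{\sqrt{V_e^+}}.$$

The numerator is the conditional variance of the step that $V$ takes at $e$. Both possible new values lie in $[0,V_e^+]$. Let $\phi(x)=\frac83(x-x^{3/2})$, so that $\phi''(x)=-2/\sqrt x$. If $V_e^+>0$, the function $\phi(x)+x^2/\sqrt{V_e^+}$ is concave on $[0,V_e^+]$. Each summand is therefore at most the conditional expected decrease of $\phi(V)$ at that step. As $\phi(F)=0$, we get
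$$\mathbf EQ(T)\le\phi(V_0)\le\tfrac83V_0.$$
Markov's inequality gives (B.2).

Let $V^*$ be the largest value of $V$ along the tracing. Doob's inequality gives $P\{V^*>x\}\le V_0/x$. For a bridge $e$ we have $V_e^+\le V^*$, so $L(v)\le6\sqrt{V^*}$ whenever $Q(v)\le6$. Also $V_0\le\sqrt{V^*}$. The definition of $K$ now gives
$$(V_0+K^*-s)_+\le\Big(7\sqrt{V^*}-\frac s3\Big)_++\sum_{e\text{ checkpoint}}\Big(V_0^e+\max_vK^e(v)-\frac{2s}3\Big)_+.$$

The first term has expectation at most
$$\int_{s/3}^\infty\frac{49V_0}{x^2}\,dx=\frac{147V_0}s.$$
For the sum, condition each term on $\zeta_e$ and use induction on the number of nodes. By (B.2), its expectation is at most
$$441\cdot\frac3{2s}\cdot\frac49V_0=\frac{294V_0}s.$$
The two bounds add up to $441V_0/s$. A network with one node has no bridges, which starts the induction. ∎

## C. Proof of Theorem 3.1

Let $H=\{o\to A,\ o\not\to T\}$ and $\alpha=P(H)$. We may assume that $\alpha>0$. Put $w=\alpha/2$.

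**Step 1: Decomposing by the first relay.** List the relays as $a_1,a_2,\dots$, and on $H$ let $a^*$ be the first one in the list that is reached. Let $\Gamma_i$ be the set of nodes that reach $T\cup\{a_1,\dots,a_{i-1}\}$. Then $H$ is the disjoint union of the events $\{o\notin\Gamma_i,\ o\to a_i\}$.

Fix $i$ and a set $\Gamma$ with $o\notin\Gamma$, and let $Z$ be the set of edges with head in $\Gamma$. The event $\Gamma_i=\Gamma$ depends only on the edges of $Z$. It forces every edge entering $\Gamma$ from outside to be closed. Conditional on this event, the tracing thus has the same law as under $P^Z$.

Index the pairs $(i,\Gamma)$ by $j$. Write $\pi_j=P\{\Gamma_i=\Gamma\}$, $Z_j=Z$ and $v_j=a_i$. For any nonnegative functions $\Phi(v)$ of the tracing,
$$\sum_j\pi_j\,\mathbf E^{Z_j}\big[\Phi(v_j)1\{o\to v_j\}\big]=\mathbf E\big[\Phi(a^*)1_H\big].\tag{C.1}$$

**Step 2: Restoring the missing edges.** Fix a set $Z$ and a relay $a$. For a record $\xi$, let $\xi^\circ$ be the record with the edges of $Z$ erased.

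Draw $\omega$ from $P$, and run the tracing on the configuration $\omega^Z$ obtained by closing $Z$. Given the final record, $\omega$ has law $P_{\xi_\infty^\circ}$. The event that $o\to a$ in $\omega^Z$ is increasing in $\omega$. Together with $F=0$, it implies $a\not\to T$. By Harris's inequality,
$$\mathbf E^Z\big[W(\xi_\infty^\circ)1\{o\to a\}\big]=P\{o\to a\text{ in }\omega^Z,\ F=0\}\le\delta\,P^Z\{o\to a\}.\tag{C.2}$$

**Step 3: Bounding the fall of $\log W$.** We work under $P^Z$. At the empty record, $W\ge\alpha>w$. Let $\bar\xi$ be the last record before $W$ first falls to $w$ or below, and let $\bar\xi=\xi_\infty$ if this never happens. Let $\mathcal G$ be the event that it never happens.

Call a queried edge $e$ ***safe*** if $W>w$ at all records up to $\xi_e$ and also at $\xi_e[e=1]$. Safety is determined by $\xi_e$. Closing an edge never lowers $W$. Hence $\bar\xi$ contains every safe edge, and all its other edges are closed.

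Follow $W(\xi^\circ)$ as the record grows to $\bar\xi$. An edge of $Z$ does not change it, and a closed edge does not lower it. A safe edge $e\notin Z$ multiplies it by
$$\frac{(1-r_e^\circ)^{\omega_e}}{1-p_er_e^\circ},\qquad r_e^\circ=r_e(\xi_e^\circ).$$
The record $\xi_e$ arises from $\xi_e^\circ$ by closing available edges. Repeated use of Lemma 2.2(ii) therefore gives
$$r_e^\circ\le r_e(\xi_e)<1.\tag{C.3}$$
In particular, $W(\xi^\circ)$ stays positive by induction along the tracing, and these ratios are well defined.

Define
$$U=-\log W(\bar\xi^\circ)\ge0,\qquad h_e=-\log(1-r_e^\circ),\qquad\gamma(p,r)=\log(1-pr)-p\log(1-r).$$
The function $\gamma$ vanishes at $r=0$ and is nondecreasing in $r\in[0,1)$. A safe edge $e\notin Z$ adds $(\omega_e-p_e)h_e+\gamma(p_e,r_e^\circ)$ to $U$. By (C.3),
$$U\le\log\frac1\alpha+\sum_{e\text{ safe},\,e\notin Z}(\omega_e-p_e)h_e+\Sigma,\qquad\text{where }\ \Sigma=\sum_{e\text{ safe}}\gamma\big(p_e,r_e(\xi_e)\big).$$
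Note that $\Sigma$ is a function of the tracing that does not involve $Z$.

For a safe edge, (C.3) also gives
$$h_e\le\log\frac{W(\xi_e[e=0])}{W(\xi_e[e=1])}\le\frac{\Delta_e(\xi_e)}w.$$
By Lemma 2.2(i), the middle sum multiplied by $1\{o\to a\}$ has expectation at most $\mathbf E^ZL(a)/w$. Proposition 2.1(i) then yields
$$\mathbf E^Z\big[U1\{o\to a\}\big]\le\mathbf E^Z\Big[\Big(\log\frac1\alpha+\frac{K(a)}w+\Sigma\Big)1\{o\to a\}\Big].\tag{C.4}$$

**Step 4: Averaging over the missing edges.** Under $P$, the quantity $\gamma(p_e,r_e(\xi_e))$ is the conditional expected decrease of $\log W$ at the query of $e$. For a safe edge, both possible new values of $W$ exceed $w$. The function $\log x+x^2/(2w^2)$ is convex on $[w,1]$. So this decrease is at most the conditional variance of the step divided by $2w^2$, and
$$\mathbf E\Sigma\le\frac{\mathrm{Var}(F)}{2w^2}\le\frac1{2\alpha^2}.$$

Let $U_j$ denote $U$ computed with $Z=Z_j$. By (C.1), (C.4) and $\mathbf EK^*\le42$,
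$$\sum_j\pi_j\,\mathbf E^{Z_j}\big[U_j1\{o\to v_j\}\big]\le\alpha\log\frac1\alpha+\frac{84}\alpha+\frac1{2\alpha^2}\le\frac{86}{\alpha^2}.\tag{C.5}$$

Let $\mu$ be the measure on pairs $(j,\omega)$ given by $\pi_jP^{Z_j}$, restricted to $\mathcal G\cap\{o\to v_j\}$. By (C.1), its total mass is $\alpha'=P(H\cap\mathcal G)$. Stopping the martingale $W$ when it first falls to $w$ or below shows that $P(\{F=0\}\setminus\mathcal G)\le w$. Hence $\alpha'\ge\alpha/2$.

On $\mathcal G$ we have $e^{-U}=W(\xi_\infty^\circ)$. Therefore (C.1) and (C.2) give $\int e^{-U_j}\,d\mu\le\delta\alpha$. Since $U_j\ge0$, (C.5) gives $\int U_j\,d\mu\le86/\alpha^2$. By Jensen's inequality,
$$\delta\alpha\ge\alpha'\exp\Big(-\frac{86}{\alpha^2\alpha'}\Big)\ge\frac\alpha2\exp\Big(-\frac{172}{\alpha^3}\Big).$$
Thus $\alpha^3\log(1/(2\delta))\le172<6^3$. ∎

## D. Proofs of Theorem 4.1 and Corollary 4.1

Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$. Distances are in the maximum norm, and a box is a nonempty product of finite integer intervals.

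An ***environment*** is a finite set $\Omega\subset\mathbb Z^d$ in which the contact sets $\mathcal N_x$ of some sites are fixed. The remaining sites are ***fresh***: their contact sets are independent and governed by a law $\nu'$. All paths are required to stay in $\Omega$. By Lemma 2.1, Theorem 3.1 applies in every environment. It also applies to a set of sources, which we join to an auxiliary root by edges of probability one.

### D.1 Moving from a Box to a Target

**Lemma D.1.** *For each $\varepsilon\in(0,1)$ there is $\delta\in(0,\varepsilon)$ with the following property. For every $k\ge1$ and $\kappa>0$ there is an integer $R>2k$, depending only on $\varepsilon,k,\kappa,d$, for which the statement below holds.*

*Suppose that a fresh site contacts no neighbor with probability at least $\kappa$, and all its neighbors with probability at least $\kappa$. Let $\Omega\supset\Lambda_k$ be an environment, let $T\subset\Omega$, and let $B$ be a box. Suppose that every $z$ within distance $R$ of $B$ is a fresh site of $\Omega$ and satisfies*
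$$P\{z+\Lambda_k\to T\}\ge1-\delta.$$
*Then $P\{\Lambda_k\to B,\ \Lambda_k\not\to T\}\le\varepsilon$.*

**Proof:** Put $\varepsilon'=\varepsilon/4$. Choose $\delta'\in(0,1/2)$ so that the bound of Theorem 3.1 at $\delta'$ is at most $\varepsilon'$, and set
$$\delta=\frac{\varepsilon'\delta'}{1+\log(1/\varepsilon')}.$$

Call a translate of $\Lambda_k$ ***full*** if each of its sites contacts all its neighbors. For fresh sites this has probability $\eta\ge\kappa^{(2k+1)^d}$. Let $n=\lceil\eta^{-1}\log(1/\varepsilon')\rceil$. Choose $n_0\ge n(8k+1)^d$ depending only on $\varepsilon,k,\kappa,d$. Then choose $R$ with $R-2k\ge\kappa^{-n_0}/\varepsilon'$.

Let $B_j$ be the set of sites within distance $j$ of $B$. If $0\in B_R$, the hypothesis with $z=0$ proves the lemma. Otherwise $\Lambda_k$ is disjoint from $B_j$ for $k<j\le R-k$. For such $j$, let $I_j$ be the set of sites of $B_j$ reached from $\Lambda_k$ by a path whose other sites lie outside $B_j$. The set $I_j$ lies in $B_j\setminus B_{j-1}$ and is determined by the contact sets outside $B_j$. It is nonempty whenever $\Lambda_k\to B$.

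Consider the event that $I_j$ is nonempty and that none of its sites contacts anyone. On this event the outbreak never enters $B_{j-1}$, so these events are disjoint for different $j$. Hence
$$\sum_j\kappa^{n_0}P\{1\le|I_j|\le n_0\}\le1.$$
Fix a $j$ with $P\{1\le|I_j|\le n_0\}\le\varepsilon'$.

Let $\mathcal H$ be generated by the contact sets of the sites in $B_j$. Define the relays by
$$A=\big\{y\in B_j:\ P\{y\to T\mid\mathcal H\}\ge1-\delta'\big\}.$$
The set $A$ is $\mathcal H$-measurable, so Theorem 3.1 applies conditionally on $\mathcal H$. It gives
$$P\{\Lambda_k\to A,\ \Lambda_k\not\to T\}\le\varepsilon'.$$

For each $y\in B_j$, fix a translate $\Lambda(y)$ of $\Lambda_k$ with $y\in\Lambda(y)\subset B_j$. If $\Lambda(y)$ is full, then $y$ reaches all of it. By the definition of $A$ and Harris's inequality,
$$\delta'\,P\{\Lambda(y)\text{ is full},\ y\notin A\}\le P\{\Lambda(y)\text{ is full},\ \Lambda(y)\not\to T\}\le\eta\delta.$$

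If $|I_j|>n_0$, we can select $n$ points of $I_j$ at mutual distances greater than $4k$. Their cubes $\Lambda(y)$ are disjoint, and the selection is independent of $\mathcal H$. If none of the selected points is a relay, then either no selected cube is full, or some selected point has a full cube and is not a relay. Thus
$$P\{|I_j|>n_0,\ I_j\cap A=\varnothing\}\le(1-\eta)^n+\frac{n\eta\delta}{\delta'}\le2\varepsilon'.$$
The three bounds add up to $4\varepsilon'=\varepsilon$. ∎

### D.2 Choice of Scales

Let $\nu$ be as in Theorem 4.1. Put $\beta=1/500$ and $\varepsilon=\beta^2/(d+10)$, and take $\delta$ from Lemma D.1.

A ***patch*** of $\Lambda_\ell$ is obtained by setting one coordinate to $\ell$ or $-\ell$ and restricting each other coordinate to $[0,\ell]$ or $[-\ell,0]$. The $d2^d$ patches cover the boundary of $\Lambda_\ell$ and are equivalent under lattice symmetries.

Since $\theta(\nu)>0$, ergodicity shows that almost surely some site starts an infinite outbreak. Choose $k$ so that the outbreak from $\Lambda_k$ is finite with probability less than $\delta^{d2^d}$. By symmetry and Harris's inequality, for every $\ell>k$ and every patch $S$ of $\Lambda_\ell$,
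$$P\{\Lambda_k\to S\text{ within }\Lambda_\ell\}>1-\delta.\tag{D.1}$$

The numbers $\int(1-t)^{2d}\,d\nu$ and $\int t^{2d}\,d\nu$ are positive. Choose $\kappa>0$ smaller than both. Take $R$ from Lemma D.1, and fix $\ell=(d+10)R$.

These two integrals and the probabilities in (D.1) are continuous in $\nu$. The strict inequalities therefore hold for all $\nu'$ in a neighborhood of $\nu$. From here on we work under such a $\nu'$.

For $x\in\mathbb Z^2\times\{0\}^{d-2}$, define a tile and its core by
$$\Pi_x=10\ell x+[-5\ell,5\ell)^d,\qquad M_x=10\ell x+\Lambda_{2\ell}.$$

**Lemma D.2.** *Let $x$ and $y$ be adjacent. In any environment that contains $\Lambda_k$ and in which $\Pi_x\cup\Pi_y$ consists of fresh sites,*
$$P\{\Lambda_k\to M_x,\ \Lambda_k\not\to M_y\}\le\beta^2.$$

**Proof:** Define boxes $B^0,\dots,B^{d+10}$ as follows.

- For $0\le n\le d$, the box $B^n$ has the same center as $M_x$. Its half-width is $\ell+nR$ in the first $n$ coordinates and $2\ell+nR$ in the others.
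- For $n>d$, the box $B^n$ is a cube of half-width $\ell+nR$. Its center is moved a distance $(n-d)\ell$ toward the center of $M_y$.

Then $B^0=M_x$ and $B^{d+10}=M_y$.

Let $z$ be within distance $R$ of $B^{n-1}$. The cube $z+\Lambda_\ell$ lies within distance $4\ell$ of the segment joining the two centers, and hence in $\Pi_x\cup\Pi_y$.

One of its patches lies in $B^n$. If $n\le d$, take the face in coordinate $n$ that points toward the center of $B^{n-1}$. If $n>d$, take the face that points in the direction $y-x$. In each remaining coordinate, take the half that points toward the center of $B^{n-1}$. In such a coordinate, an offset $t$ from the center becomes an offset of size at most $\max(|t|,\ell)$, as required.

By (D.1), Lemma D.1 applies with $B=B^{n-1}$ and $T=B^n$. Summing its conclusion over the $d+10$ steps proves the lemma. ∎

### D.3 Building an Infinite Outbreak

**Proof of Theorem 4.1:** We examine sites $x$ of $\mathbb Z^2\times\{0\}^{d-2}$ one at a time, starting with $0$. Examining $x$ means revealing the contact sets in $\Pi_x$. Let $\Omega_x$ be the union of the tiles revealed up to and including that step. Declare $x$ ***good*** if both of the following hold, and ***bad*** otherwise.

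(a) $\Lambda_k\to M_x$ within $\Omega_x$.

(b) For each unexamined neighbor $y$ of $x$, the conditional probability that $\Lambda_k\to M_y$ within $\Omega_x\cup\Pi_y$, given all that has been revealed, is at least $1-\beta$.

At each step, examine the first unexamined site, in a fixed order, that is adjacent to a good site. Stop if there is none.

We claim that each examined site $x$ is bad with conditional probability at most $5\beta$, given the past.

Condition (a) is automatic for $x=0$. Any other $x$ has a good neighbor $x'$ that was examined earlier. Given $\Omega_{x'}$ and its contact sets, the event in (b) for the pair $(x',x)$ depends only on $\Pi_x$, which is still fresh. That event implies (a). So (a) fails with probability at most $\beta$.

Next, fix an unexamined neighbor $y$. Apply Lemma D.2 in the environment $\Omega_x\cup\Pi_y$, with the previously revealed tiles fixed. By Markov's inequality, the probability that (a) holds and (b) fails for this $y$ is at most $\beta^2/\beta=\beta$. There are at most four such neighbors, which proves the claim.

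By successive conditioning, any $n$ specified sites are all examined and found bad with probability at most $(5\beta)^n=100^{-n}$.

If the procedure stops, then either $0$ is bad, or the good sites form a finite connected set all of whose outside neighbors are bad. In the second case the origin is surrounded by a circuit of bad sites, with diagonal steps allowed. There are at most $n8^n$ such circuits of length $n$. The procedure therefore stops with probability at most
$$\frac1{100}+\sum_{n\ge4}n\Big(\frac8{100}\Big)^n<1.$$

With positive probability there are infinitely many good sites. By (a), the outbreak from $\Lambda_k$ is then infinite, even within the slab $\mathbb Z^2\times[-5\ell,5\ell)^{d-2}$. Hence some site of $\Lambda_k$ starts an infinite outbreak with positive probability. Translation invariance gives $\theta(\nu')>0$. ∎

**Proof of Corollary 4.1:** The map $\lambda\mapsto\nu_\lambda$ is continuous, and $\nu_\lambda$ is never the point mass at $1$. Suppose that $\theta(\nu_{\lambda_c})>0$. Then $\lambda_c>0$, and Theorem 4.1 gives survival at some smaller rate. This contradicts the definition of $\lambda_c$.

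Finally, $\theta(\nu_\lambda)$ is the decreasing limit of the probabilities of reaching the boundary of $\Lambda_n$, each of which is continuous in $\lambda$. It is therefore upper semicontinuous, and so tends to zero as $\lambda\downarrow\lambda_c$. ∎
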